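\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\pH}{{}^p\!H}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\pt}{\mathrm{pt}}
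\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title{Satake equivalence for real groups with connected minimal parabolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a derived geometric Satake equivalence for every real reductive group whose minimal parabolic subgroups are connected, and we show that this hypothesis is necessary. Through the real-symmetric correspondence, this gives the equivalence predicted by Ben-Zvi, Sakellaridis and Venkatesh for every symmetric variety with hyperspherical cotangent bundle. It also identifies the Plancherel algebra with the predicted Hamiltonian variety. The new cases include $Sp(p,q)$, $SO^*(2n)$, $E_{6(-14)}$ and $E_{7(-25)}$. The proof computes the rank of a Poisson bracket at one point.
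\end{abstract}

\maketitle

\section{Introduction}

Derived Satake equivalences for real groups were obtained in \cite{CMNO} for $GL_n(\mathbb H)$, in \cite{CO} for $PSO(2n-1,1)$ and $PE_6(F_4)$, and in \cite{CDMN} for $U(p,q)$. Here we find all the connected real groups that admit an equivalence of this form.

Let $G_\R$ be a real form of a connected complex reductive group $G$. We assume throughout that the Lie group $G_\R$ is connected. Let $X=G/K$ be the associated symmetric variety. Let $L_\R$ be a Levi factor of a minimal parabolic subgroup, and let $M_\R$ be the maximal compact subgroup of $L_\R$. The minimal parabolic is connected exactly when $M_\R$ is.

Let $G_X^\vee\subset G^\vee$ be the dual group of $G_\R$ constructed in \cite{N}. It commutes with an $\fsl_2$-triple $(e,h,f)$ conjugate to the principal triple of the dual Levi subgroup $L^\vee$. Put
\[\fq_X=\fg^\vee_e/\fg_X^\vee,\]
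where $\fg^\vee_e$ is the centralizer of $e$, and place the $k$-eigenspace of $h$ in degree $k+2$. When $M_\R$ is connected, Section \ref{list} defines an explicit representation $S_X$ of $G_X^\vee$, which we place in degree $1$. Let $V_X$ be the graded representation with
\[\cO(V_X)=\Sym(S_X\oplus\fq_X).\]
This is an ordinary polynomial ring, viewed as a dg-algebra with zero differential. We write $D^{G_X^\vee}(\cO(V_X))$ for the dg-category of its equivariant dg-modules, and $D_{L^+G_\R}(\Gr_\R)$ for the real Satake category. Our main result is the following.

\begin{thm}[Theorem \ref{main}]\label{intro1}
If $M_\R$ is connected, there is an equivalence of dg-categories
\[D_{L^+G_\R}(\Gr_\R)\simeq D^{G_X^\vee}(\cO(V_X))\]
extending the real geometric Satake equivalence of \cite{N}. If $M_\R$ is disconnected, there is no such equivalence, whatever graded algebra is put in place of $\cO(V_X)$.
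\end{thm}

The theorem covers the groups of \cite{CMNO,CO,CDMN}. It also covers $Sp(p,q)$, $SO^*(2n)$, $Spin(n,1)$ for $n\geq3$, $E_{6(-14)}$ and $F_{4(-20)}$, as well as $Spin(2n,2)$ and $E_{7(-25)}$ once their centers are enlarged to compact tori. In the following examples $U$ is the standard representation of $\fg_X^\vee=\fsp_{2p}$, the symbol $\wedge_0^2$ denotes the primitive part of $\wedge^2$, and $W[k]$ has its coordinates in degree $k$. Each central circle of $G_\R$ adds a summand $\C[2]$.
\[
\begin{array}{l|l}
\fg_\R&V_X\\ \hline
\fsp(p,p+k)&\wedge^2U[4]\oplus U[2k+1]\oplus U[2k+3]\oplus\bigoplus_{j=1}^k\C[4j]\\
\so^*(4p)&\wedge^2U[4]\oplus U[1]^{\oplus2}\\
\mathfrak e_{6(-14)}&\wedge_0^2U[6]\oplus U[5]^{\oplus 2}\oplus\C[2]\oplus\C[4]\oplus\C[8]\\
\mathfrak e_{7(-25)}&\wedge_0^2U[8]\oplus U[1]^{\oplus2}\oplus\C[4]\oplus\C[12]\\
\mathfrak f_{4(-20)}&U[5]\oplus U[11]\oplus\C[4]\oplus\C[8]\oplus\C[12]
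\end{array}
\]

The proof uses the results of \cite{N} and the formality and semisimplicity theorems of \cite{CN,CY}. These reduce the problem to computing one Ext algebra $A$, the Plancherel algebra of \cite{BZSV}. We show that $A$ is a Poisson domain of known transcendence degree, and that its bracket has full rank at a point of the closed orbit. This forces $\Spec A$ to be a homogeneous vector bundle. The key steps are the splitting in Theorem \ref{splitting} and the inequality in Lemma \ref{inequality}. The classification of real forms enters only through a dimension count.

The generic stabilizer of $G$ on $T^*X$ is the complexification of $M_\R$. So our hypothesis is the one under which $T^*X$ is hyperspherical and \cite{BZSV} predicts a dual. Let $LX$ be the loop space of $X$.

\begin{thm}[Theorem \ref{symmetric}]\label{intro2}
If $M_\R$ is connected, there is an equivalence of dg-categories
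\[D_{L^+G}(LX)\simeq D^{G_X^\vee}(\cO(V_X))\]
compatible with the Hecke action of $\Rep(G^\vee)$. As a graded Hamiltonian $G^\vee$-variety, $\Spec A$ is the Whittaker induction of $S_X$ along $G_X^\vee\times SL_2\to G^\vee$.
\end{thm}

\begin{remark}
Spherical varieties of rank one are treated in \cite{D}, under a hypothesis on the loop space. In \cite{CDMN} the authors state that they expect to treat the Hermitian symmetric spaces without roots of type N in forthcoming work. Up to central factors, those spaces are covered by Theorem \ref{intro2}.

The description of $A$ in Section \ref{equiv}, with its quantization and moment map, follows \cite{BFN}, \cite{Na} and \cite[\S8]{BZSV}; see \cite{G} for related results on general reductive subgroups. Theorem \ref{splitting} is a graded form of Weinstein's splitting theorem \cite{W}. The linear algebra that precedes it is modelled on \cite[\S3.6]{BZSV}, where smoothness is an assumption.
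\end{remark}

For arbitrary $G_\R$ the method describes the subcategory $D_0$ generated by the unit object under the Hecke action, up to one tensor factor. Put
\begin{equation}\label{defect}
c_X=2\dim G_X^\vee+2\rk K-\rk G-\dim\fg_e^\vee .
\end{equation}

\begin{thm}[Proposition \ref{fibre} and Theorem \ref{splitting}]\label{intro3}
For every connected $G_\R$ there is an equivalence
\[D_0\simeq D^{G_X^\vee}(\Sym(\Sigma\oplus\fq_X)\otimes C).\]
Here $\Sigma$ is a symplectic representation placed in degree $1$, and $C$ is a connected graded domain of transcendence degree $c_X-\dim\Sigma$.
\end{thm}

As an application of Theorem \ref{intro1}, we compute the Ext groups between all $\IC$-complexes and their costalks at the base point (Corollary \ref{stalks}).

\begin{remark}
We do not determine $C$, or describe the objects outside $D_0$, when $M_\R$ is disconnected. We also do not prove that the equivalences are monoidal. For $U(p,q)$, the theorem of \cite{CDMN} includes compatibility with the whole derived Satake category of $G$. We prove compatibility with $\Rep(G^\vee)$ and with the Ext algebra of that category, which acts through the moment map, but we do not treat higher coherences.
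\end{remark}

\section{Notation and results on real groups}

\subsection{Real groups}
Let $\theta$ be the Cartan involution of $G$, so that $K=G^\theta$ is connected. Fix a maximal $\theta$-split torus $S$ and a maximal torus $T\supset S$. Put $L=Z_G(S)$ and $M=Z_K(S)$, and let $W_X$ be the little Weyl group. Let $\Lambda_T$ and $\Lambda_S$ be the coweight lattices, and define $\sigma:\Lambda_T\to\Lambda_S$ by $\sigma(\nu)=\nu-\theta\nu$. We use a Borel subgroup contained in the complexified minimal parabolic, and write $\Lambda_S^+$ for the dominant elements of $\Lambda_S$. Let $2\rho$ be the sum of the positive roots of $G$. Let $h$ be the sum of the positive roots of $L$, viewed as a cocharacter of $G^\vee$. For $V\in\Rep(G^\vee)$, we write $V_k$ for the $k$-eigenspace of $h$.

\subsection{Real affine Grassmannian}
The $L^+G_\R$-orbits $\Gr_\R^\lambda$ on $\Gr_\R=LG_\R/L^+G_\R$ are indexed by $\lambda\in\Lambda_S^+$. The orbit $\Gr_\R^\lambda$ has real dimension $2\langle\rho,\lambda\rangle$ and is a vector bundle over the real flag manifold of type $\lambda$. Its stabilizer is homotopy equivalent to $Z_{K_\R}(\lambda)$, and its closure contains only orbits $\Gr_\R^\mu$ with $\mu\leq\lambda$; see \cite[\S3.6]{N}.

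The category $D_{L^+G_\R}(\Gr_\R)$ is the ind-completion of the bounded equivariant constructible dg-category, and similarly for $D_{L^+G}(LX)$. Coefficients are complex. The components of $\Gr_\R$ with even-dimensional orbits carry a middle perverse $t$-structure. We write $\IC_\lambda$ for the $\IC$-complex of $\Gr_\R^\lambda$ with constant coefficients, and $\delta=\IC_0$.

Let $\cS_V$ be the perverse sheaf on the complex affine Grassmannian $\Gr$ attached to $V\in\Rep(G^\vee)$. Let $\psi(V)$ be its specialization to $\Gr_\R$. This is a nearby cycles complex in a proper family, so it has the same hypercohomology as $\cS_V$. The Hecke action of $V$ is convolution with $\psi(V)$, and $D_0$ is generated by the objects $\psi(V)$. Set
\[A=\bigoplus_{V\text{ irreducible}}V^*\otimes\Ext^*(\delta,\psi(V)).\]
This is a graded $G^\vee$-algebra under convolution of morphisms, and
\[(A\otimes V)^{G^\vee}=\Ext^*(\delta,\psi(V)).\]
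Twisting the product of a graded algebra by $(-1)^{ij}$ in bidegree $(i,j)$ does not change its isomorphism class, so we suppress Koszul signs. Commutativity is always meant in the ungraded sense.

\subsection{Dual groups}
We use the following two theorems.

\begin{thm}[{\cite[\S1, Theorem 8.5.1 and \S10]{N}}]\label{nadler}
\leavevmode
\begin{enumerate}
\item The functor $\psi$ is monoidal, and convolution on $\Gr_\R$ is $t$-exact.
\item The subquotients of the sheaves $\pH^k\psi(V)$ form a tensor category equivalent to $\Rep(G_X^\vee)$, where $G_X^\vee\subset G^\vee$ is a connected reductive subgroup centralizing $h$. We write the equivalence as $U\mapsto\cF_U$. There are isomorphisms $\pH^k\psi(V)\simeq\cF_{V_k}$, compatible with tensor products.
\item The group $G_X^\vee$ has weight lattice $\sigma(\Lambda_T)$ and Weyl group $W_X$. The irreducible representation $U_\lambda$ of highest weight $\lambda$ corresponds to $\IC_\lambda$. We have $H^*(\Gr_\R,\cF_U)=U$, with the weight $\mu$ in degree $\langle\rho,\mu\rangle$. A weight $\mu$ occurs only if $t^\mu$ lies in the support of $\cF_U$.
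\item The Lie algebra $\fg_X^\vee$ depends only on $\fg_\R$, is additive in $\fg_\R$, and is given by \cite[Table 1]{N}.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Theorem 1.1 and Corollaries 1.5, 1.7, 1.10]{CN}, \cite{CY}}]\label{cn}
\leavevmode
\begin{enumerate}
\item There is an equivalence $D_{L^+G}(LX)\simeq D_{L^+G_\R}(\Gr_\R)$ that commutes with the Hecke action of $\Rep(G^\vee)$ and sends $\omega_{L^+X}$ to $\delta$.
\item Each $\psi(V)$ is the direct sum of its shifted perverse cohomology sheaves.
\item The dg-algebra underlying $A$ is formal. Consequently $D_0\simeq D^{G^\vee}(A)$, with $\psi(V)$ going to $A\otimes V$ and the Hecke action going to tensor product.
\end{enumerate}
\end{thm}

\subsection{The real groups with connected $M_\R$}\label{list}

\begin{lemma}\label{classification}
If $M_\R$ is connected, every simple factor of $\fg_\R$ appears in Table \ref{table}.
\end{lemma}

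\begin{proof}
Let $\alpha,\beta$ be restricted roots, and let $m_\beta$ be the multiplicity of $\beta$. The element $\alpha^\vee(-1)\in M_\R$ acts on the real root space of $\beta$ with determinant $(-1)^{m_\beta\langle\beta,\alpha^\vee\rangle}$. This is positive because $M_\R$ is connected. So a root of odd multiplicity pairs evenly with every coroot, and is therefore a long root in a component of type $C_p$ or $BC_p$ with $p\geq1$. The list now follows from the table of multiplicities in \cite[Chapter X, Table VI]{H}.
\end{proof}

\begin{table}[ht]
\small
\[
\begin{array}{l|c|c|c|c|c|c}
\fg_\R&\rk G&\rk K&\fg_X^\vee&e&\dim\fg_e^\vee&c_X\\ \hline
\text{compact}&r&r&0&\text{regular}&r&0\\
\text{complex }\mathfrak h&2r&r&\mathfrak h^\vee&0&2\dim\mathfrak h&0\\
\fsl_p(\mathbb H)&2p-1&p&\fsl_p&(2^p)&2p^2-1&0\\
\so(2n-1,1)&n&n-1&\fsl_2&(2n-3,1^3)&n+4&0\\
\mathfrak e_{6(-26)}&6&4&\fsl_3&D_4&18&0\\ \hline
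\su(p,p+k),\ k\geq1&2p+k-1&=&\fsp_{2p}&(k,1^{2p})&4p^2+4p+k-1&0\\
\fsp(p,p+k),\ k\geq1&2p+k&=&\fsp_{2p}&(2k+1,2^{2p})&4p^2+4p+k&0\\
\so^*(4p+2)&2p+1&=&\fsp_{2p}&(2^{2p},1^2)&4p^2+4p+1&0\\
\mathfrak e_{6(-14)}&6&=&\fsp_4&A_3&26&0\\
\mathfrak f_{4(-20)}&4&=&\fsp_2&C_3&10&0\\ \hline
\su(p,p)&2p-1&=&\fsp_{2p}&0&4p^2-1&4p\\
\so^*(4p)&2p&=&\fsp_{2p}&(2^{2p})&4p^2&4p\\
\so(2n,2)&n+1&=&\fsp_4&(2n-3,1^5)&n+13&8\\
\mathfrak e_{7(-25)}&7&=&\fsp_6&D_4&37&12\\
\fsp(p,p)&2p&=&\fsp_{2p}&(2^{2p},1)&4p^2+2p&2p\\
\so(2n,1),\ n\geq2&n&=&\fsp_2&(2n-2,1^2)&n+4&2
\end{array}
\]
\caption{The sign $=$ means $\rk K=\rk G$. The principal nilpotent $e$ of $L^\vee$ is named by its Jordan type or Bala--Carter label in $\fg^\vee$. The dimensions $\dim\fg_e^\vee$ are from \cite[\S6.1 and \S8.4]{CM}.}
\label{table}
\end{table}

Call a simple factor \emph{special} if it lies in one of the last six rows. A special factor has restricted roots $\pm x_i\pm x_j$ of even multiplicity $m$ and $\pm2x_i$ of odd multiplicity $l$, where $1\leq i,j\leq p$ and $i\neq j$. In the order of the table, $l=1,1,1,1,3,2n-1$. The corresponding factor of $\fg_X^\vee$ is $\fsp_{2p}$; let $U$ be its standard representation. We define $S_X$ as a sum over the special factors:
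\[S_X=\bigoplus_{l=1}U^{\oplus2}\ \oplus\ \bigoplus_{l>1}U .\]
Lemma \ref{ext1} shows that each $U$ is a representation of $G_X^\vee$. The rank one symmetric space attached to the root $2x_p$ is the even sphere of dimension $l+1$. Thus $S_X$ is the representation that \cite[\S4.3]{BZSV} attaches to the colors of even sphere type.

\begin{lemma}\label{count}
If $M_\R$ is connected, then $c_X=\dim S_X$.
\end{lemma}

\begin{proof}
Both sides depend only on $\fg_\R$ and are additive. A compact central line contributes $0+2-1-1=0$ to \eqref{defect}, and a split one contributes $2+0-1-1=0$. For simple factors the equality is the last column of Table \ref{table}.
\end{proof}

\section{Equivariant cohomology and the Poisson bracket}\label{equiv}

Let $\iota:\Gr_K\to\Gr$ be the embedding of the affine Grassmannian of $K$. For an $L^+G$-equivariant complex $\cF$ on $\Gr$, put
\[\Phi(\cF)=H^*_{L^+K}(\Gr_K,\iota^!\cF).\]
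The $!$-restriction of $\cF\tilde\boxtimes\cG$ to $\Gr_K\tilde\times\Gr_K$ is $\iota^!\cF\tilde\boxtimes\iota^!\cG$. Taking the twisted external product and pushing forward along the convolution map therefore gives an associative product
\[\Phi(\cF)\otimes\Phi(\cG)\to\Phi(\cF\star\cG),\]
natural in both arguments; compare \cite{BFN}. Adding equivariance for loop rotation gives a functor $\Phi_\hbar$ with the same structure, where $H^*_{\Gm}(\pt)=\C[\hbar]$.

\begin{lemma}\label{bfn}
There is an isomorphism of graded $G^\vee$-algebras $A\simeq\bigoplus_VV^*\otimes\Phi(\cS_V)$.
\end{lemma}

\begin{proof}
By Theorem \ref{cn}(1) we may compute on $LX$. The complex $\cS_V\star\omega_{L^+X}$ is the direct image, along the ind-proper action map
\[LG\times^{L^+G}L^+X\to LX,\]
of the $!$-pullback of $\cS_V$ from $\Gr$. The group $L^+G$ acts transitively on $L^+X$ with stabilizer $L^+K$, and the fiber of the action map over the base point is $\Gr_K$. Base change gives
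\[\Ext^*(\omega_{L^+X},\cS_V\star\omega_{L^+X})=\Phi(\cS_V).\]
For two successive Hecke modifications of the base point, the locus where both stay in $L^+X$ is $\Gr_K\tilde\times\Gr_K$. The same base change identifies composition of morphisms with the product on $\Phi$.
\end{proof}

\begin{lemma}\label{parity}
The module $\Phi(\cS_V)$ is free over $H_K^*(\pt)$. The module $\Phi_\hbar(\cS_V)$ is free over $H_K^*(\pt)[\hbar]$, and its quotient by $\hbar$ is $\Phi(\cS_V)$.
\end{lemma}

\begin{proof}
Let $V$ be irreducible. The costalks of $\cS_V$ lie in degrees of a single parity \cite{Lu}. Each Schubert cell of $\Gr_K$ is a complex affine space inside one $L^+G$-orbit. So the $!$-restriction of $\cS_V$ to a cell has constant cohomology sheaves in degrees of that parity. Filtering by cells, we find that $H^*(\Gr_K,\iota^!\cS_V)$ lies in one parity. Since $K$ is connected, the spectral sequences for equivariant cohomology degenerate.
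\end{proof}

\begin{prop}\label{domain}
The algebra $A$ is a commutative domain with $A^{G^\vee}=H_K^*(\pt)$. The geometric generic fiber of $\Spec A\to\Spec H_K^*(\pt)$ is the quotient of $G^\vee$ by a torus of dimension $\rk G-\rk K$. In particular,
\[\trdeg A=\dim G+2\rk K-\rk G.\]
\end{prop}

\begin{proof}
The invariants are $\Phi(\cS_0)=H_K^*(\pt)$. Let $T_K$ be a maximal torus of $K$. Its centralizer $T'$ in $G$ is a maximal torus. Let $F$ be an algebraic closure of the fraction field of $H_{T_K}^*(\pt)$. By Lemma \ref{parity}, $A$ embeds in $A_F=A\otimes_{H_K^*(\pt)}F$.

The functor $\omega(V)=H^*_{T_K}(\Gr,\cS_V)\otimes F$ is a fiber functor on $\Rep(G^\vee)$ \cite[\S2]{YZ}. Hence $\bigoplus_VV^*\otimes\omega(V)\simeq F[G^\vee]$. Forgetting supports gives a map $A_F\to F[G^\vee]$, and this map is multiplicative. To see this, identify $\Gr_K\subset\Gr$ with the based polynomial loop groups of compatible compact forms. Both products are then given by external product followed by direct image along multiplication.

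The $T_K$-fixed points of $\Gr$ are the points $t^\nu$ with $\nu\in\Lambda_{T'}$. Those in $\Gr_K$ have $\nu\in\Lambda_{T_K}$. The localization theorem gives a decomposition
\[\omega(V)=\bigoplus_{\nu\in\Lambda_{T'}}\omega(V)_\nu\]
that is compatible with tensor products. The summand $\omega(V)_\nu$ has the dimension of the costalk at $t^\nu$, which is the multiplicity of $\nu$ in $V$. So the decomposition comes from a maximal torus of $G^\vee_F$.

Localization also shows that $\Phi(\cS_V)\otimes F$ maps isomorphically onto the sum of the $\omega(V)_\nu$ with $\nu\in\Lambda_{T_K}$. Thus $A_F$ is the ring of invariants in $F[G^\vee]$ of the subgroup with character group $\Lambda_{T'}/\Lambda_{T_K}$. This character group is free of rank $\rk G-\rk K$.
\end{proof}

\begin{prop}\label{poisson}
The algebra $A$ has a $G^\vee$-invariant Poisson bracket of degree $-2$ that vanishes on $A^{G^\vee}\times A^{G^\vee}$. The derived Satake category of $G$ provides an equivariant map $\fg^\vee\to A^2$, $\xi\mapsto\mu_\xi$, such that $\{\mu_\xi,a\}=\xi a$ for all $a\in A$.
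\end{prop}

\begin{proof}
The algebra $A_\hbar=\bigoplus_VV^*\otimes\Phi_\hbar(\cS_V)$ is a flat deformation of the commutative algebra $A$. So $\hbar^{-1}[a,b]$ defines a Poisson bracket on $A$. The invariant subalgebra $H_K^*(\pt)[\hbar]$ of $A_\hbar$ is commutative.

By \cite[\S2]{BF}, the sheaves $\cS_V$ with their loop-equivariant Ext groups form the monoidal category of free Harish-Chandra bimodules $U_\hbar(\fg^\vee)\otimes V$. The inclusion $\fg^\vee\subset U_\hbar(\fg^\vee)$ thus gives a morphism $u:\cS_0\to\cS_{(\fg^\vee)^*}[2]$. The two morphisms
\[u\star\mathrm{id},\ \mathrm{id}\star u:\ \cS_V\to\cS_{(\fg^\vee)^*\otimes V}[2]\]
differ by $\hbar$ times the action map of $V$. (In \cite{BF} the group is semisimple. In general, the semisimple part of $u$ is pulled back from the adjoint group. The central part consists of classes in $H_G^2(\pt)$, whose left and right actions on a component of $\Gr$ differ by $\hbar$ times its degree.)

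Put $\mu=\Phi_\hbar(u)(1)$. For $a\in\Phi_\hbar(\cS_V)$, naturality gives $\mu a=\Phi_\hbar(u\star\mathrm{id})(a)$ and $a\mu=\Phi_\hbar(\mathrm{id}\star u)(a)$. After normalizing the sign of $u$, we obtain $[\mu_\xi,a]=\hbar\,\xi a$.
\end{proof}

\section{The closed orbit}

Let $Z=G^\vee/G_X^\vee$, with base point $x$. We grade $\cO(Z)=\bigoplus_VV^*\otimes V^{G_X^\vee}$ by the action of $h$ on $V^{G_X^\vee}$.

\begin{lemma}\label{retraction}
There is a surjection $A\to\cO(Z)$ of graded $G^\vee$-algebras, and it has a section as a map of graded $G^\vee$-algebras.
\end{lemma}

\begin{proof}
Applying $\pH^0$ to a morphism $\delta\to\psi(V)[n]$ gives a morphism $\delta\to\cF_{V_n}$, that is, an element of $V_n^{G_X^\vee}$. This defines the map. It is multiplicative by Theorem \ref{nadler}(1),(2) and surjective by Theorem \ref{cn}(2). Let $\fm$ be its kernel.

A morphism in $(\fm\otimes V)^{G^\vee}$ factors through an object of ${}^pD^{\leq-1}$. Since convolution is $t$-exact, a morphism $\delta\to\psi(V)[n]$ in $(\fm^j\otimes V)^{G^\vee}$ factors through an object of ${}^pD^{\leq-j}$. For fixed $V$ and $n$, it therefore vanishes once $j$ is large. Thus each isotypic component of $A$ under $G^\vee\times\Gm$ meets $\fm^j$ trivially for large $j$.

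Since $Z$ is smooth and affine, an equivariant graded section $\cO(Z)\to A/\fm^j$ lifts to $A/\fm^{j+1}$. The lifts form an affine space on which the reductive group $G^\vee\times\Gm$ acts rationally, so one of them is equivariant and graded. The successive lifts stabilize on each isotypic component and define the section.
\end{proof}

Fix such a section. Let $\fa\subset\cO(Z)$ be the ideal of $x$, and put
\[B=A/\fa A.\]
Define the \emph{weight} of an element of $A$ to be its degree plus its $h$-eigenvalue. The ideal $\fa$ is homogeneous for the weight, and we grade $B$ by weight. Evaluation at $x$ gives an augmentation $B\to\C$.

\begin{prop}\label{fibre}
\leavevmode
\begin{enumerate}
\item We have $A=(\cO(G^\vee)\otimes B)^{G_X^\vee}$. The ring $B$ is a domain, and
\[\trdeg B=\dim G_X^\vee+2\rk K-\rk G.\]
\item There is an equivalence $\Xi:D_0\simeq D^{G_X^\vee}(B)$ with $\Xi(\cF_U)\simeq B\otimes U$. It turns the Hecke action of $V$ into tensor product with $\bigoplus_kV_k[-k]$.
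\item We have $\Ext^i(\delta,\cF_U)=(B^i\otimes U)^{G_X^\vee}$. In particular, $B^0=\C$ and $B^i=0$ for $i<0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The first statement is descent along $G^\vee\to Z$. The map $G^\vee\times\Spec B\to\Spec A$ is a torsor under the connected group $G_X^\vee$. So the other statements follow from Proposition \ref{domain}.

(2) By the same descent, restriction to the fiber over $x$, regraded by $h$, is an equivalence $D^{G^\vee}(A)\simeq D^{G_X^\vee}(B)$. Composing with Theorem \ref{cn}(3) gives $\Xi$. It has the stated Hecke property, and $\Xi(\psi(V))=\bigoplus_kB\otimes V_k[-k]$.

For a morphism $\phi:\psi(V)\to\psi(V')[n]$, the map $\Xi(\phi)\otimes_B\C$ is the map that $\phi$ induces on perverse cohomology. For trivial $V$ this is the definition of $A\to\cO(Z)$. The general case follows by duality in $\Rep(G^\vee)$, since total perverse cohomology is monoidal.

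An irreducible $U$ is a summand of some $V_k$. The projector onto $B\otimes U$ then corresponds to an idempotent of $\psi(V)[k]$. The image of this idempotent has perverse cohomology $\cF_U$, concentrated in degree $0$, so it is $\cF_U$.

(3) This follows from (2), because $\delta$ and $\cF_U$ are perverse.
\end{proof}

\section{Extensions of degree one}

\begin{lemma}\label{ext1}
If $M_\R$ is connected, then $\sigma(\Lambda_T)=\Lambda_S$, and $B^1$ contains a subrepresentation isomorphic to $S_X$.
\end{lemma}

\begin{proof}
The map $T\to S$, $t\mapsto t\theta(t)^{-1}$, is surjective. Its kernel is the centralizer in $M$ of a maximal torus of $M$, which is connected. Hence $\sigma$ is surjective.

Fix a special factor. Let $\varepsilon_1,\dots,\varepsilon_p\in\Lambda_S$ be the coroots of $2x_1,\dots,2x_p$, and put $\lambda=\varepsilon_1$. Then
\[\langle\rho,\varepsilon_i\rangle=m(p-i)+l\]
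is odd. Put $N=\langle\rho,\lambda\rangle$, so that $\Gr_\R^\lambda$ has dimension $2N$.

Suppose that $\mu\in\Lambda_S^+$ and $\mu<\lambda$. Then $\mu$ lies in the coroot lattice of this factor and is strictly shorter than $\lambda$. As $\lambda$ is the coroot of a longest restricted root, $|\langle\beta,\mu\rangle|<2$ for every root $\beta$. A nonzero minuscule coweight is not in the coroot lattice, so $\mu=0$. The closure of $\Gr_\R^\lambda$ is therefore contained in $\Gr_\R^\lambda\cup\{t^0\}$.

By Theorem \ref{nadler}(3), the weights of $U_\lambda$ are the $\pm\varepsilon_i$, each with multiplicity one, and possibly $0$. A shift of $\IC_\lambda$ is a summand of $\psi(V)$ for an irreducible $V$, so $H^*(\IC_\lambda)$ lies in a single parity. This excludes the weight $0$. Hence $U_\lambda$ is the standard representation $U$ of $\fsp_{2p}$, and $H^*(\IC_\lambda)$ has a basis in degrees $\pm(l+jm)$ for $0\leq j<p$.

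The orbit $\Gr_\R^\lambda$ retracts onto a real flag manifold $F_\lambda$. Its Bruhat cells are indexed by the $\pm\varepsilon_i$, and their dimensions are $jm$ and $N+jm$ for $0\leq j<p$. Let $i_0$ be the inclusion of $t^0$. There is a long exact sequence
\[\cdots\to H^k(i_0^!\IC_\lambda)\to H^k(\IC_\lambda)\to H^{k+N}(F_\lambda)\to H^{k+1}(i_0^!\IC_\lambda)\to\cdots\]
in which $H^k(i_0^!\IC_\lambda)=0$ for $k\leq0$. Thus $H^{<N}(F_\lambda)\simeq H^{<0}(\IC_\lambda)$ has dimension $p$, which is the number of cells of dimension less than $N$. These cells are even-dimensional and the others are odd-dimensional, so all cellular differentials vanish. Hence $\dim H^N(F_\lambda)=1$ and $H^{N+1}(F_\lambda)=0$. Since $H^0(\IC_\lambda)=0$, we get
\[\dim H^1(i_0^!\IC_\lambda)=1+\dim H^1(\IC_\lambda)=\begin{cases}2&\text{if }l=1,\\1&\text{if }l>1.\end{cases}\]
The costalk vanishes in lower degrees and $K$ is connected, so this space is $\Ext^1(\delta,\IC_\lambda)$. Now apply Proposition \ref{fibre}(3) to each special factor.
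\end{proof}

\section{Ext algebras}

We regard $x$ as a point of $\Spec A$, with maximal ideal $\fn=\fa\oplus\fm$. In this section all gradings are by weight. The cotangent space at $x$ is
\[\mathsf T=\fn/\fn^2=\fa/\fa^2\oplus\mathsf N,\qquad \mathsf N=B^{>0}/(B^{>0})^2 .\]
The conormal space $\mathsf N$ lies in weights $\geq1$. The formula $\pi(da,db)=\{a,b\}(x)$ defines a $G_X^\vee$-invariant skew form on $\mathsf T$, which pairs weight $i$ with weight $2-i$. Let $R$ be its radical. Elements $a_i$ with $\det(\{a_i,a_j\})\neq0$ are algebraically independent, so $\mathsf T/R$ is finite-dimensional.

For $\xi\in\fg_k^\vee$, the element $\mu_\xi$ has weight $k+2$. Identify $\fg^\vee$ with its dual by an invariant form. Then the functional $\xi\mapsto\mu_\xi(x)$ is an element $e\in\fg_2^\vee$ fixed by $G_X^\vee$. From $\pi(d\mu_\xi,da)=(\xi a)(x)$ we obtain
\begin{equation}\label{linear}
d\mu(\fg^\vee)^\perp=\mathsf N\supset R,\qquad
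d\mu_\xi\in R\iff\xi\in\fg_X^\vee,\qquad
d\mu_\xi\in\mathsf N\iff[\xi,e]=0 .
\end{equation}

\begin{lemma}\label{triple}
The pair $(e,h)$ extends to an $\fsl_2$-triple that commutes with $G_X^\vee$ and is conjugate to the principal triple of $L^\vee$. Moreover,
\[\mathsf N/R=\Sigma\oplus\fq_X,\]
where $\Sigma$ is the part of weight $1$. The form $\pi$ is nondegenerate on $\Sigma$.
\end{lemma}

\begin{proof}
Let $\xi\in\fg_{-2}^\vee$ commute with $e$. Then $d\mu_\xi$ is an element of $\mathsf N$ of weight $0$, so it vanishes. By \eqref{linear}, $\xi\in\fg_X^\vee\subset\fg_0^\vee$, and so $\xi=0$. By duality, $[\fg_0^\vee,e]=\fg_2^\vee$. Thus $e$ lies in the open orbit of $Z_{G^\vee}(h)$ on $\fg_2^\vee$. This orbit also contains the principal nilpotent of $L^\vee$, whose neutral element is $h$. The third member of the triple is determined by $e$ and $h$, so $G_X^\vee$ fixes it.

In the symplectic space $\mathsf T/R$, the subspace $\mathsf N/R$ is the orthogonal of the image of $\fg^\vee$. By \eqref{linear}, the radical of $\pi$ on $\mathsf N/R$ is therefore $\fg_e^\vee/\fg_X^\vee=\fq_X$, which lies in weights $\geq2$. Conversely, every element of $\mathsf N/R$ of weight $\geq2$ is in this radical, because $\mathsf N$ has no weights $\leq0$.
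\end{proof}

Choose graded $G_X^\vee$-stable subspaces $E_0\subset\fa$ and $E_1\subset\fm$ that map isomorphically onto $\fa/\fa^2$ and $\mathsf N/R$. Then $\pi$ is nondegenerate on $E=E_0\oplus E_1$. Put $C=B/E_1B$.

\begin{thm}\label{splitting}
There is an isomorphism of graded $G_X^\vee$-algebras
\[B\simeq\Sym(\Sigma\oplus\fq_X)\otimes C .\]
The ring $C$ is a connected graded domain with $\trdeg C=c_X-\dim\Sigma$.
\end{thm}

\begin{proof}
Let $z_i$ be a homogeneous basis of $E$. View the matrix $\Pi=(\{z_i,z_j\})$ as a matrix over $B$. Its determinant is homogeneous and nonzero at $x$, so it is a nonzero constant. Hence for each $y\in E^*$ there is a unique $B$-linear combination $D_y:A\to B$ of the derivations $\{z_i,-\}$ such that $D_y(z)=y(z)$ for all $z\in E$. The assignment $y\mapsto D_y$ is linear, graded and $G_X^\vee$-equivariant.

Let $y\in E_1^*$, extended by zero on $E_0$. Then $D_y$ kills $\fa=E_0+\fa^2$, so it descends to a derivation of $B$. This derivation is a sum of derivations of negative degree, so it is locally nilpotent. We may therefore define a homomorphism of graded $G_X^\vee$-algebras
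\[\tau:B\to C\otimes\Sym(E_1)=C\otimes\cO(E_1^*),\qquad \tau(b)(y)=\exp(D_y)\,b \bmod E_1B .\]
We have $\tau(z)=1\otimes z$ for $z\in E_1$, and $\tau$ induces the identity of $C$ modulo $E_1$.

Filter both sides by powers of the ideal generated by $E_1$. These filtrations are finite in each degree. The map $\operatorname{gr}\tau$ is a left inverse of the natural surjection $C\otimes\Sym(E_1)\to\operatorname{gr}B$. So $\operatorname{gr}\tau$ is bijective, and so is $\tau$. The remaining claims follow from Proposition \ref{fibre} and Lemma \ref{triple}.
\end{proof}

Note that $\mathsf N^1=B^1$, and that $R^1\subset B^1$ maps isomorphically onto $C^1$.

\begin{lemma}\label{inequality}
Let $P\subset C^1$ be a finite-dimensional subrepresentation, and let $Y\subset P^*$ be the spectrum of the subalgebra it generates. Let $o$ be the maximal dimension of a $G_X^\vee$-orbit in $Y$. Then
\[\trdeg C\geq\dim Y+o .\]
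\end{lemma}

\begin{proof}
Consider the Dirac bracket $A\times A\to C$ given by
\[\{a,b\}'=\{a,b\}-\sum_{i,j}\{a,z_i\}\,(\Pi^{-1})_{ij}\,\{z_j,b\}.\]
It is a skew biderivation of weight $-2$, and it vanishes when one argument lies in $E$. So it descends to $C$. It has two further properties.
\begin{itemize}
\item For $\xi\in\fg_X^\vee$ we have $\{\mu_\xi,b\}'=\xi b$. Indeed, $\{\mu_\xi,z_i\}=\xi z_i$ lies in $E$, which maps to zero in $C$.
\item For $a,b\in C^1$ we have $\{a,b\}'=0$. Indeed, this element lies in $C^0=\C$, so it can be evaluated at $x$, and $a$ has a representative with $da\in R$.
\end{itemize}

The Dirac bracket defines a skew form on the space $\Omega$ of K\"ahler differentials of the fraction field of $C$ over $\C$. This space has dimension $\trdeg C$. The span $\Omega_P$ of the $da$ with $a\in P$ has dimension $\dim Y$, and it is isotropic by the second property. By the first property, the span of the $d\mu_\xi$ with $\xi\in\fg_X^\vee$ pairs with $\Omega_P$ with rank $o$. So the map $\Omega/\Omega_P\to\Omega_P^*$ has rank at least $o$.
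\end{proof}

\begin{thm}\label{computation}
If $M_\R$ is connected, then $C=\C$ and $\Sigma\simeq S_X$. Thus $B\simeq\cO(V_X)$ as graded $G_X^\vee$-algebras.
\end{thm}

\begin{proof}
Embed $S_X$ in $B^1$ by Lemma \ref{ext1}, and let $P=S_X\cap R$, viewed inside $C^1$. Then $S_X/P$ embeds in $\Sigma$. By Lemma \ref{count} and Theorem \ref{splitting},
\begin{equation}\label{upper}
\trdeg C=\dim S_X-\dim\Sigma\leq\dim P .
\end{equation}
Suppose that $P\neq0$. Write $P=\bigoplus_jU_j^{\oplus r_j}$, where the $U_j$ are the standard representations of distinct special factors and $r_j\in\{1,2\}$. Put $u=\sum_j\dim U_j$, and let $Y$ and $o$ be as in Lemma \ref{inequality}. The group $\prod_jSp(U_j)$ acts on $Y$ through $G_X^\vee$.

The variety $Y$ is irreducible and lies in no hyperplane of $P^*$. So all components of a general point of $Y$ are nonzero. Since $Sp(U_j)$ is transitive on nonzero vectors, $\dim Y\geq o\geq u$. If every $r_j$ equals $1$, then $\dim P=u<\dim Y+o$.

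Suppose instead that some $r_j$ equals $2$. We claim that $\dim Y>u$. Otherwise $Y$ has an open orbit, and projecting to the first copy of each representation has finite fibers on this orbit. Let $v,v'$ be the two components in $U_j^*$ of a point of the orbit. The stabilizer of $v$ in $Sp(U_j)$ is connected, so it fixes $v'$. Its only fixed vectors are the multiples of $v$, so $v'=cv$ for a scalar $c$. This linear relation holds on the whole orbit and hence on $Y$, which is impossible. The claim follows, and $\dim P\leq2u<\dim Y+o$.

In both cases Lemma \ref{inequality} contradicts \eqref{upper}. Hence $P=0$. Now \eqref{upper} gives $\trdeg C=0$ and $\Sigma\simeq S_X$. A connected graded domain of transcendence degree zero is $\C$.
\end{proof}

\begin{remark}
The factor $C$ in Theorem \ref{intro3} is needed in general. For the split forms of $G_2$, $F_4$ and $E_8$ we have $h=0$ and $B=A$. The proof of Lemma \ref{parity} shows that $A$ lies in even degrees. So $\Sigma=0$, and $\trdeg C$ equals $16$, $56$ and $256$ respectively.
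\end{remark}

\section{Derived Satake equivalence for real groups}

\begin{lemma}\label{generation}
We have $D_0=D_{L^+G_\R}(\Gr_\R)$ if and only if $M_\R$ is connected.
\end{lemma}

\begin{proof}
Suppose that $M_\R$ is connected. The group $Z_{K_\R}(\lambda)$ is a maximal compact subgroup of a real Levi subgroup containing $L_\R$, so $M_\R$ meets all of its components. Thus all stabilizers are connected, and all equivariant local systems on orbits are trivial. By Lemma \ref{ext1}, every $\lambda\in\Lambda_S^+$ lies in $\sigma(\Lambda_T)$. By Theorems \ref{nadler}(3) and \ref{cn}(2), every $\IC_\lambda$ is then a summand of a shift of some $\psi(V)$. These complexes generate the category.

Suppose that $M_\R$ is disconnected. Choose a regular $\lambda\in\Lambda_S^+\cap\sigma(\Lambda_T)$. The orbit $\Gr_\R^\lambda$ has stabilizer homotopy equivalent to $M_\R$, so it carries a nontrivial irreducible equivariant local system. The $\IC$-extension of this local system is not in $D_0$. Indeed, the perverse cohomology of a bounded constructible object of $D_0$ has only composition factors $\IC_\mu$ with constant coefficients.
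\end{proof}

\begin{thm}\label{main}
If $M_\R$ is connected, there is an equivalence of dg-categories
\[D_{L^+G_\R}(\Gr_\R)\simeq D^{G_X^\vee}(\cO(V_X))\]
that sends $\cF_U$ to $\cO(V_X)\otimes U$ and turns the Hecke action of $V\in\Rep(G^\vee)$ into tensor product with $\bigoplus_kV_k[-k]$.

If $M_\R$ is disconnected, there is no graded $G_X^\vee$-algebra $B'$ with an equivalence $D_{L^+G_\R}(\Gr_\R)\simeq D^{G_X^\vee}(B')$ sending each $\cF_U$ to $B'\otimes U$.
\end{thm}

\begin{proof}
The first statement combines Proposition \ref{fibre}(2), Theorem \ref{computation} and Lemma \ref{generation}. For the second, the modules $B'\otimes U$ generate $D^{G_X^\vee}(B')$, while the sheaves $\cF_U$ generate only $D_0$.
\end{proof}

For the next theorem we recall \cite[\S3.5 and Theorem 3.6.1]{BZSV}. A smooth affine graded Hamiltonian variety is \emph{hyperspherical} if its invariant rational functions Poisson commute, its generic stabilizer is connected, its moment image meets the nilpotent cone, and its grading is neutral.

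Neutrality is a condition at a point of the closed $G^\vee\times\Gm$-orbit, with stabilizer $H\subset G^\vee$. The grading must act on that orbit through a cocharacter that centralizes $H$ and lies in an $\fsl_2$-triple with the value of the moment map. After twisting by this cocharacter, the symplectic normal space must have weight one. The cited theorem says that a hyperspherical variety is the Whittaker induction of its symplectic normal space along $H\times SL_2$.

\begin{thm}\label{symmetric}
If $M_\R$ is connected, there is an equivalence of dg-categories
\[D_{L^+G}(LX)\simeq D^{G_X^\vee}(\cO(V_X))\]
compatible with the Hecke action of $\Rep(G^\vee)$. With the bracket and moment map of Proposition \ref{poisson}, the variety $\Spec A\simeq G^\vee\times^{G_X^\vee}V_X$ is hyperspherical. It is the Whittaker induction of $S_X$ along $G_X^\vee\times SL_2\to G^\vee$.
\end{thm}

\begin{proof}
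The equivalence follows from Theorems \ref{main} and \ref{cn}(1). Proposition \ref{fibre}(1) and Theorem \ref{computation} give $\Spec A\simeq G^\vee\times^{G_X^\vee}V_X$, which is smooth and affine.

Since $C=\C$, we have $R=0$, so the Poisson tensor is nondegenerate at $x$. Its degeneracy locus is closed and stable under $G^\vee\times\Gm$. Every orbit closure for this group contains $Z$, because $V_X^*$ has positive weights. So the degeneracy locus is empty.

By Proposition \ref{domain}, the generic stabilizer is a torus, and the field of invariant rational functions is the fraction field of $A^{G^\vee}$. This field is Poisson commutative by Proposition \ref{poisson}. The moment image contains the nilpotent element $e$. Lemma \ref{triple} gives neutrality, with $H=G_X^\vee$ and symplectic normal space $\Sigma^*\simeq S_X$.
\end{proof}

\begin{corollary}\label{stalks}
Suppose that $M_\R$ is connected, and let $\lambda,\mu\in\Lambda_S^+$. Then
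\[\Ext^i(\IC_\mu,\IC_\lambda)=\operatorname{Hom}_{G_X^\vee}\bigl(U_\mu,\ \cO(V_X)^i\otimes U_\lambda\bigr).\]
In particular, the category of equivariant perverse sheaves on $\Gr_\R$ is semisimple if and only if $\fg_\R$ has no special factor. The costalk of $\IC_\lambda$ at the base point has Poincar\'e polynomial
\[\sum_i\dim H^i(i_0^!\IC_\lambda)\,q^i=\frac{\sum_i\dim(\cO(V_X)^i\otimes U_\lambda)^{G_X^\vee}q^i}{\sum_i\dim H_K^i(\pt)\,q^i}.\]
\end{corollary}

\begin{proof}
The first formula follows from Theorem \ref{main}. The criterion for semisimplicity follows because $\cO(V_X)^1=S_X$. By Lemma \ref{parity}, the equivariant costalk $\Ext^*(\delta,\IC_\lambda)$ is a summand of a free $H_K^*(\pt)$-module, so it is free. Its quotient by the augmentation ideal is therefore $H^*(i_0^!\IC_\lambda)$.
\end{proof}

\begin{thebibliography}{CMNO}

\bibitem[BZSV]{BZSV} D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.

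\bibitem[BF]{BF} R. Bezrukavnikov and M. Finkelberg, \emph{Equivariant Satake category and Kostant--Whittaker reduction}, Mosc. Math. J. 8 (2008), 39--72.

\bibitem[BFN]{BFN} A. Braverman, M. Finkelberg and H. Nakajima, \emph{Ring objects in the equivariant derived Satake category arising from Coulomb branches}, Adv. Theor. Math. Phys. 23 (2019), 253--344.

\bibitem[CDMN]{CDMN} T.-H. Chen, S. K. Devalapurkar, M. Macerato and D. Nadler, \emph{Relative Langlands duality for linear periods}, arXiv:2610.31771.

\bibitem[CMNO]{CMNO} T.-H. Chen, M. Macerato, D. Nadler and J. O'Brien, \emph{Quaternionic Satake equivalence}, arXiv:2207.04078.

\bibitem[CN]{CN} T.-H. Chen and D. Nadler, \emph{Real groups, symmetric varieties and Langlands duality}, arXiv:2403.13995.

\bibitem[CO]{CO} T.-H. Chen and J. O'Brien, \emph{Lorentzian and Octonionic Satake equivalence}, arXiv:2409.03969.

\bibitem[CY]{CY} T.-H. Chen and L. Yi, \emph{Singularities of orbit closures in loop spaces of symmetric varieties}, arXiv:2310.20006.

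\bibitem[CM]{CM} D. Collingwood and W. McGovern, \emph{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem[D]{D} S. K. Devalapurkar, \emph{ku-theoretic spectral decompositions for spheres and projective spaces}, arXiv:2402.03995.

\bibitem[G]{G} V. Ginzburg, \emph{Pointwise purity, derived Satake equivalence, and symplectic duality}, preprint, 2025.

\bibitem[H]{H} S. Helgason, \emph{Differential geometry, Lie groups, and symmetric spaces}, Academic Press, 1978.

\bibitem[Lu]{Lu} G. Lusztig, \emph{Singularities, character formulas, and a $q$-analog of weight multiplicities}, Ast\'erisque 101--102 (1983), 208--229.

\bibitem[N]{N} D. Nadler, \emph{Perverse sheaves on real loop Grassmannians}, Invent. Math. 159 (2005), 1--73.

\bibitem[Na]{Na} H. Nakajima, \emph{S-dual of Hamiltonian $\mathbf G$ spaces and relative Langlands duality}, arXiv:2409.06303.

\bibitem[W]{W} A. Weinstein, \emph{The local structure of Poisson manifolds}, J. Differential Geom. 18 (1983), 523--557.

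\bibitem[YZ]{YZ} Z. Yun and X. Zhu, \emph{Integral homology of loop groups via Langlands dual groups}, Represent. Theory 15 (2011), 347--369.

\end{thebibliography}

\end{document}
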